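\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\skp}[1]{\langle#1\rangle}

\begin{document}

\title[Gaussian behavior of diagonal marginals]{On the Gaussian behavior of diagonal marginals and signed sums of log-concave random variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every isotropic convex body in $\R^n$ and every orthonormal basis, one of the directions $(\pm1,\dots,\pm1)/\sqrt n$ is both subgaussian and supergaussian with absolute constants. More generally, any centered jointly log-concave random variables can be given signs so that their sum satisfies Bernstein's inequality as if they were independent. This statement contains both the answer to Milman's question on subgaussian directions and the Koml\'os bound. For uncorrelated variables we obtain the Gaussian constant up to a factor $1+\eps$. The main step is to construct a density with bounded Fisher information matrix inside all the normalized $L_p$-centroid bodies and all their polars.
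\end{abstract}
\maketitle

\section{Introduction}

Let $K\subseteq\R^n$ be an isotropic convex body with isotropic constant $L_K$. A direction $\theta\in S^{n-1}$ is called subgaussian if the volume of $\{x\in K:|\skp{x,\theta}|\geq tL_K\}$ is at most $2e^{-ct^2}$ for all $t$. It is called supergaussian if this volume is at least $e^{-Ct^2}$ for $1\leq t\leq c\sqrt n$. Milman asked whether a subgaussian direction always exists, and Pivovarov \cite{Pi} raised the supergaussian question. Alonso-Guti\'errez and Prochno \cite{AP} proved both estimates for the average over the sphere, the first one for $t\leq n^{1/4}$, in their study of the mean width of random polytopes.

The model case is that of unconditional bodies. Bobkov and Nazarov \cite{BN} proved that for these bodies the diagonal direction $(1,\dots,1)/\sqrt n$ is subgaussian, and Klartag \cite{K2} proved that its marginal is almost Gaussian. For general bodies Milman's question was known up to logarithmic factors \cite{K1,GPV}, until Letwin and Mikulincer \cite{LM} answered it in 2026; see also \cite{GPT}. These results use the freedom to look for $\theta$ anywhere on the sphere. Good directions can be rare: for the cross-polytope, a random direction loses a factor $\sqrt{\log n}$.

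Our first purpose is to show that, up to a choice of signs, the theorem of Bobkov and Nazarov needs no symmetry and no relation between the body and the basis. Given an orthonormal basis $e_1,\dots,e_n$, we call the vectors $n^{-1/2}\sum_i\pm e_i$ its \emph{diagonal directions}.

\begin{thrm}\label{diagonal}
There are absolute constants $c,C>0$ such that for every isotropic convex body $K\subseteq\R^n$ and every orthonormal basis there is a diagonal direction $\theta$ with
$$
e^{-Ct^2}\leq|\{x\in K:|\skp{x,\theta}|\geq tL_K\}|\leq 2e^{-ct^2}.
$$
The upper bound holds for all $t\geq0$ and the lower bound for $1\leq t\leq c\sqrt n$.
\end{thrm}

The upper bound has a form in which the dimension does not appear. We prove it, together with Theorem \ref{diagonal}, in Section \ref{SEC signs}.

\begin{thrm}\label{Bernstein}
Let $(\xi_1,\dots,\xi_n)$ be a centered log-concave random vector with arbitrary covariance. Put $\sigma^2=\sum_i\Var\xi_i$ and $b^2=\max_i\Var\xi_i$. Then there are signs $\eps_i=\pm1$ such that $S=\sum_i\eps_i\xi_i$ satisfies
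$$
(\E|S|^p)^{1/p}\leq C(\sigma\sqrt p+bp)\qquad\text{for all }p\geq1.
$$
Consequently $\Pro(|S|\geq t)\leq2\exp(-c\min\{t^2/\sigma^2,t/b\})$ for all $t\geq0$.
\end{thrm}

Let $v_1,\dots,v_n$ be vectors of length at most $1$, and take $\xi_i=\skp{X,v_i}$, where $X$ has independent symmetric exponential coordinates. Dividing by $p$ and letting $p\to\infty$ gives $\|\sum_i\eps_iv_i\|_{\ell_\infty}\leq C$. Thus Theorem \ref{Bernstein} contains the Koml\'os conjecture, recently proved by Guo, Fang and Lu \cite{GFL}. We use their total variation criterion, so we do not claim a new proof of that result.

Joint log-concavity cannot be replaced by log-concavity of all linear combinations. If $\xi_i=Rg_i$, with $R^2$ exponential and $g_i$ standard Gaussian, all independent, then every signed sum has the law of $\sqrt n\,\xi_1$, whose tails are only exponential.

For uncorrelated variables we also recover the constant in the Gaussian exponent. This is proved in Section \ref{SEC sharp}.

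\begin{thrm}\label{Cramer}
In the setting of Theorem \ref{Bernstein}, assume that the $\xi_i$ are uncorrelated, and let $0<\eps<1$. Then there are signs such that $S=\sum_i\eps_i\xi_i$ satisfies
$$
(1-\eps)\frac{\sigma^2s^2}{2}\leq\log\E e^{sS}\leq(1+\eps)\frac{\sigma^2s^2}{2}
\qquad\text{whenever }|s|\leq\frac{c\,\eps^{5/2}}{b}.
$$
\end{thrm}

In particular, every basis has a diagonal direction whose marginal obeys the central limit theorem and has Gaussian moderate deviations in any prescribed range $t=o(\sqrt n)$ (Corollary \ref{moderate}). Independent exponential variables show that the order $1/b$ of the interval is optimal. We do not claim that the exponent $5/2$ is optimal, and our proofs give no algorithm for finding the signs.

These results rest on a property of the $L_p$-centroid bodies $Z_p$ of an isotropic log-concave vector $X$ in $\R^n$. Define
$$
\mathcal G(X)=\bigcap_{1\leq p\leq n}\Big(\sqrt{n/p}\;Z_p\ \cap\ \sqrt{np}\;Z_p^\circ\Big).
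$$
If $X$ is Gaussian, all these sets are Euclidean balls with radius of order $\sqrt n$. In general, if $\theta\in S^{n-1}$ and $\sqrt n\,\theta\in C\mathcal G(X)$, then the first $n$ moments of $\skp{X,\theta}$ are of Gaussian order.

\begin{thrm}\label{density}
Let $X$ be an isotropic log-concave vector in $\R^n$, and let $B$ be a closed symmetric convex set of Gaussian measure at least $1/2$. There is an even probability density $f$, supported in $C(\mathcal G(X)\cap B)$, such that
$$
\int\frac{(\partial_ef)^2}{f}\,dx\leq1\qquad\text{for every }e\in S^{n-1}.
$$
\end{thrm}

The closest earlier result is due to Brazitikos \cite[Theorems 5.1, 5.3 and 5.4]{Br}. Using geometric averages of independent copies, he constructed such a density inside a convex body with identity covariance, and deduced a Koml\'os bound for its norm. This corresponds to the single set $Z_n$ in the definition of $\mathcal G(X)$. Subgaussian estimates require the \emph{polar} bodies, and all values of $p$ at once. The polar of an isotropic body can be far from isotropic \cite{K3}, so the result of \cite{Br} does not apply to it directly.

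In Section \ref{SEC density} we also use geometric averages, but we apply them to the score of a smoothed sum of $n/p$ copies of $X$. Convexity places this score in a multiple of $Z_p^\circ$. The resulting densities are close to the Gaussian one in every direction, with errors that are summable over dyadic $p$. We then merge them by applying the Gaussian correlation inequality to Ornstein--Uhlenbeck paths.

\section{Preliminaries and Notation}

We write $|\cdot|$ for the Euclidean norm and for volume, and $\|\zeta\|_p=(\E|\zeta|^p)^{1/p}$. The support function, the gauge and the polar of a symmetric convex set $L$ are $h_L$, $\|\cdot\|_L$ and $L^\circ$. The standard Gaussian measure on $\R^n$, and also its density, is $\gamma$. The letters $c,C,c_1,C_1,\dots$ stand for positive absolute constants, and $a\sim b$ means $ca\leq b\leq Ca$.

A random vector is isotropic if it is centered with covariance $I$. A convex body $K$ of volume $1$ is isotropic if the uniform distribution on $K/L_K$ is isotropic for some $L_K>0$. The centroid bodies $Z_p=Z_p(X)$ are defined by $h_{Z_p}(\theta)=\|\skp{X,\theta}\|_p$.

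We refer to \cite{BGVV} for the following standard facts. A real log-concave variable $\zeta$ satisfies Borell's inequality
\begin{equation}\label{Borell}
\|\zeta\|_p\leq\|\zeta\|_q\leq C\frac qp\|\zeta\|_p,\qquad1\leq p\leq q.
\end{equation}
By the inequalities of Paley--Zygmund and Markov, for $p,t\geq1$,
\begin{equation}\label{tails}
\Pro\big(|\zeta|\geq\tfrac12\|\zeta\|_p\big)\geq e^{-Cp},\qquad
\Pro\big(|\zeta|> Ct\|\zeta\|_p\big)\leq e^{-tp}.
\end{equation}
If $\zeta$ is centered, then $\Pro(\zeta\geq0)\geq1/e$. If $X$ is uniform on a centered convex body in $\R^n$, then $\|\skp{X,\theta}\|_\infty\leq C\|\skp{X,\theta}\|_n$.

We will use three deeper results on log-concave vectors.

\begin{thrm}\label{known}
Let $X$ be an isotropic log-concave vector in $\R^n$.
\begin{enumerate}
\item \textup{(\cite{BKL,SZ})} $\Var\varphi(X)\leq C_P\,\E|\nabla\varphi(X)|^2$ for every locally Lipschitz $\varphi$, where $C_P$ is an absolute constant.
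\item \textup{(\cite{KL})} The density of $X$ is bounded by $C^n$.
\item \textup{(\cite{Pa})} $(\E|X|^r)^{1/r}\leq C(\sqrt n+r)$ for $r\geq1$.
\end{enumerate}
\end{thrm}

We also need Royen's Gaussian correlation inequality \cite{Ro}: for a centered Gaussian vector $G$ and even log-concave functions $F_1,F_2$,
\begin{equation}\label{GCI}
\E F_1(G)F_2(G)\geq\E F_1(G)\,\E F_2(G).
\end{equation}

The next standard lemma lets us change the order of a moment by summing independent copies.

\begin{lem}\label{copies}
If $\zeta_1,\dots,\zeta_m$ are independent copies of a symmetric log-concave variable $\zeta$ and $p\geq1$, then $\|\zeta_1+\dots+\zeta_m\|_{mp}\sim m\|\zeta\|_p$.
\end{lem}

\begin{proof}
By \eqref{tails}, all the $\zeta_i$ are at least $\frac12\|\zeta\|_p$ with probability at least $2^{-m}e^{-Cmp}$. This gives the lower bound. Also by \eqref{tails}, $|\zeta|$ is stochastically dominated by $C\|\zeta\|_p(1+\mathcal E/p)$, where $\mathcal E$ is standard exponential. A sum of $m$ independent copies of $\mathcal E$ has $L_{mp}$-norm at most $Cmp$, and the upper bound follows.
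\end{proof}

Finally, for $\psi$ in the Sobolev space $H^1(\gamma)$ we put $J(\psi)=\int\nabla\psi\otimes\nabla\psi\,d\gamma$. We call $\psi$ \emph{normalized} if $\psi\geq0$ and $\int\psi^2d\gamma=1$. In that case $4J(\psi)$ is the Fisher information matrix of $\psi^2\gamma$ relative to $\gamma$.

\section{A density on the centroid bodies and their polars}\label{SEC density}

In this section we prove Theorem \ref{density}. Replacing $X$ by $(X-X')/\sqrt2$, with $X'$ an independent copy, changes each $Z_p$ by a factor at most $\sqrt2$. We therefore assume that $X$ is symmetric.

Fix an integer $1\leq m\leq n$. Take independent copies $X_i$ of $X$ and an independent standard Gaussian vector $G$, and put
$$
S=\frac{X_1+\dots+X_m}{\sqrt m},\qquad Y=\frac{S+G}{\sqrt2},\qquad p=\frac nm,\qquad\eta=\frac{5C_P}{m}.
$$
The vector $Y$ is isotropic, with density $e^{-U}$, where $U$ is smooth and even and $0\preceq\nabla^2U\preceq2I$. Let $u(y)=\nabla U(y)-y$. Since $\nabla U(Y)=\sqrt2\,\E[G\,|\,Y]$, we have
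\begin{equation}\label{twomaps}
Y+u(Y)=\nabla U(Y),\qquad Y-u(Y)=\sqrt2\,\E[S\,|\,Y].
\end{equation}
We first show that both maps are close to the identity in each fixed direction.

\begin{lem}\label{score}
For every $e\in S^{n-1}$ we have $\E\skp{u(Y),e}^2\leq\eta$ and $\E|\nabla u(Y)e|^2\leq\eta$.
\end{lem}

\begin{proof}
We use a Stein kernel as in \cite{CFP}. By the Poincar\'e inequality and the Riesz representation theorem, there is a vector field $w$ with $\E|w(X)|^2\leq C_P$ such that
$$
\E\skp{X,e}\varphi(X)=\E\skp{w(X),\nabla\varphi(X)}
$$
for all Lipschitz $\varphi$. Linear functions give $\E w(X)=e$. Hence $\bar w=\frac1m\sum_iw(X_i)$ satisfies $\E|\bar w-e|^2\leq C_P/m$ and $\E\skp{S,e}\varphi(S)=\E\skp{\bar w,\nabla\varphi(S)}$.

With independent standard Gaussian vectors $G_1,G_2$, realize $Y$ as
$$
Y=\sqrt{2/3}\;Y'+\sqrt{1/3}\;G_2,\qquad Y'=\tfrac{\sqrt3}{2}S+\tfrac12G_1.
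$$
Let $e^{-U'}$ be the density of $Y'$, and put $g(y)=\partial_eU'(y)-\skp{y,e}$. Integration by parts gives, for $\varphi\in C_c^1$,
$$
-\E g(Y')\varphi(Y')=\tfrac34\E\skp{\bar w-e,\nabla\varphi(Y')}=\tfrac32\E\skp{\bar w-e,G_1}\varphi(Y').
$$
Thus $\E g(Y')^2\leq9C_P/(4m)$.

The usual formula for the score of a convolution gives $\skp{u(y),e}=\sqrt{2/3}\;\E[g(Y')\,|\,Y=y]$, which proves the first estimate. Differentiating in $y$, we get
$$
\nabla u(y)e=2\Cov\big(g(Y'),Y'\,\big|\,Y=y\big).
$$
The conditional law of $Y'$ has a potential with Hessian at least $2I$. By the Brascamp--Lieb inequality its covariance is at most $I/2$. The Cauchy--Schwarz inequality now yields $\E|\nabla u(Y)e|^2\leq2\,\E g(Y')^2\leq\eta$.
\end{proof}

Next we locate the two vectors in \eqref{twomaps}. For the rest of this section $q=\sqrt n$.

\begin{lem}\label{location}
Let $N_m^+(x)=h_{Z_p}(x)/\sqrt{np}$ and $N_m^-(x)=\sqrt{p/n}\,\|x\|_{Z_p}$. Then
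$$
\big\|N_m^+(Y+u(Y))\big\|_q\leq C,\qquad\big\|N_m^-(Y-u(Y))\big\|_q\leq C.
$$
\end{lem}

\begin{proof}
Let $Z=Z_n(S)$. By Lemma \ref{copies}, $c\sqrt m\,Z_p\subseteq Z\subseteq C\sqrt m\,Z_p$. Therefore $N_m^-\leq C\|\cdot\|_Z$ and $N_m^+\leq Ch_Z/n$.

A $\frac12$-net of $Z^\circ$ in its own norm can be chosen with at most $5^n$ points, and $\E|\skp{S,\theta}|^n\leq1$ at each of them. Hence $\E\|S\|_Z^n\leq10^n$. The second estimate follows from \eqref{twomaps} and Jensen's inequality.

For the first one, let $L=\{U\leq U(0)+n\}$. Then $e^{-U(0)}|L|\leq e^n$, and $U\geq U(0)+n\|\cdot\|_L$ outside $L$. Thus
$$
\E\|Y\|_L^n\leq1+e^{-U(0)}\int\|y\|_L^n\,e^{-n\|y\|_L}\,dy\leq1+e^n\,\frac{n\,(2n-1)!}{n^{2n}}\leq C^n.
$$
It follows that $Z\subseteq\sqrt2Z_n(Y)\subseteq CL$. For $v\in L$, convexity gives
$$
\skp{\nabla U(y),v}\leq U(v)-U(y)+\skp{\nabla U(y),y}\leq n+2|y|^2,
$$
because $U$ is minimal at $0$ and $\nabla U$ is $2$-Lipschitz. So $N_m^+(\nabla U(Y))\leq C(1+|Y|^2/n)$, and we conclude by Theorem \ref{known}(3).
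\end{proof}

The Jacobians $I\pm\nabla u$ may be nearly singular, so these vectors need not have bounded Fisher information. We repair this with independent copies: the part of a shift that one copy cannot produce is passed on to the next.

\begin{lem}\label{series}
Assume $\eta\leq1/16$. For each choice of sign there is a normalized $\psi\in H^1(\gamma)$ with
$$
J(\psi)\preceq13\sqrt\eta\,I\qquad\text{and}\qquad\int(N_m^\pm)^q\,\psi^2\,d\gamma\leq C^q.
$$
\end{lem}

\begin{proof}
Let $\Phi(y)=y\pm u(y)$ and $\delta=\eta^{1/4}\leq1/2$. With independent copies $Y_j$ of $Y$, put
$$
\Theta=\sum_{j\geq0}\delta^j\,\Phi(Y_j).
$$
Lemma \ref{location} and the triangle inequality give $\|N_m^\pm(\Theta)\|_q\leq C$.

Fix $e\in S^{n-1}$, and define $V_0=e$ and $V_{j+1}=(I-\nabla\Phi(Y_j))V_j$. Then $V_j$ depends only on $Y_0,\dots,Y_{j-1}$. By Lemma \ref{score}, $\E|V_j|^2\leq\eta^j$, and so $e=\sum_j\nabla\Phi(Y_j)V_j$ in $L_2$. The matrix $\nabla\Phi$ is symmetric and bounded. For $\varphi\in C_c^1$, integration by parts in the variable $Y_j$ alone gives
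$$
\E\skp{\nabla\varphi(\Theta),\nabla\Phi(Y_j)V_j}=\delta^{-j}\,\E\,\varphi(\Theta)\skp{\nabla U(Y_j),V_j}.
$$
Summing over $j$, we obtain
\begin{equation}\label{ibp}
\E\,\partial_e\varphi(\Theta)=\E\,\varphi(\Theta)T_e,\qquad T_e=\sum_{j\geq0}\delta^{-j}\skp{\nabla U(Y_j),V_j}.
\end{equation}

The $j$-th term of $T_e$ has $L_2$-norm at most $\sqrt2\,\delta^j$, since $\E\skp{\nabla U(Y),v}^2\leq2|v|^2$. The $j$-th term of $\skp{\Theta,e}$ has $L_2$-norm at most $\frac54\delta^j$. The two terms with $j=0$ differ by at most $2\sqrt\eta\leq\delta$ in $L_2$. Hence
$$
\|T_e-\skp{\Theta,e}\|_2\leq7\delta.
$$
By \eqref{ibp}, $\Theta$ has a density $\rho\in W^{1,1}$ with $\partial_e\rho(x)=-\rho(x)\,\E[T_e\,|\,\Theta=x]$. The function $\psi=\sqrt{\rho/\gamma}$ therefore belongs to $H^1(\gamma)$, and
$$
4\int(\partial_e\psi)^2d\gamma=\E\big(\E[T_e-\skp{\Theta,e}\,|\,\Theta]\big)^2\leq49\sqrt\eta.\qedhere
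$$
\end{proof}

Each $m$ and each sign has given us a different density. The following lemma merges them.

\begin{lem}\label{merge}
Let $W_1,\dots,W_\ell:\R^n\to[0,\infty)$ be even convex functions. Suppose that there are normalized $\psi_j\in H^1(\gamma)$ with $J(\psi_j)\preceq\alpha_jI$ and $\int W_j\psi_j^2\,d\gamma\leq\beta_j$. Put $W=\sum_jW_j$, $\alpha=\sum_j\alpha_j$ and $\beta=\sum_j\beta_j$. Then there is a normalized $\psi\in H^1(\gamma)$ with
$$
J(\psi)\preceq(\alpha+1)I\qquad\text{and}\qquad\int W\psi^2\,d\gamma\leq\beta+1.
$$
\end{lem}

\begin{proof}
For a matrix $M\succeq0$ and a continuous function $V\geq0$, let
$$
\lambda(M,V)=\inf\Big\{\tr(MJ(\psi))+\int V\psi^2\,d\gamma:\ \psi\text{ normalized}\Big\}.
$$
Assume first that $M\succ0$. Let $(G_t)$ be the stationary Ornstein--Uhlenbeck process with Dirichlet form $\int\skp{M\nabla\psi,\nabla\psi}\,d\gamma$. It is a centered Gaussian process with continuous paths. By the Feynman--Kac formula,
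$$
F_T(V):=\E\exp\Big(-\int_0^TV(G_t)\,dt\Big)=\skp{1,e^{-TH}1}_{L_2(\gamma)},
$$
where $H$ is the operator associated with the quadratic form defining $\lambda(M,V)$. Clearly $F_T(V)\leq e^{-T\lambda(M,V)}$. If $\psi$ is normalized and bounded, positivity of the semigroup and Jensen's inequality for the spectral measure give $F_T(V)\geq(\sup\psi)^{-2}e^{-T\skp{\psi,H\psi}}$. By truncation, such functions approach the infimum. Hence
$$
\lambda(M,V)=-\lim_{T\to\infty}\frac1T\log F_T(V).
$$

Let $\tau\geq0$. Applying \eqref{GCI} to Riemann sums and passing to the limit, we get $F_T(\tau W)\geq\prod_jF_T(\tau W_j)$. Consequently
\begin{equation}\label{subadd}
\lambda(M,\tau W)\leq\sum_j\lambda(M,\tau W_j)\leq\alpha\tr M+\tau\beta.
\end{equation}
Since $\lambda$ is monotone in $M$, the final bound also holds for singular $M\succeq0$.

Let $\mathcal C$ be the set of pairs $(A,t)$, with $A$ a symmetric matrix, such that $A\succeq J(\psi)$ and $t\geq\int W\psi^2d\gamma$ for some normalized $\psi$. This set is convex, because Fisher information in each direction is convex in the density $\psi^2$. If $((\alpha+1)I,\beta+1)\notin\mathcal C$, separation gives $M\succeq0$ and $\tau\geq0$, not both zero, with
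$$
\lambda(M,\tau W)\geq(\alpha+1)\tr M+\tau(\beta+1).
$$
(When $\tau=0$ we use that compactly supported functions are dense in $H^1(\gamma)$.) This contradicts \eqref{subadd}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{density}]
Let $N$ be the gauge of $\mathcal G(X)\cap B$. By \eqref{Borell}, $cB_2^n\subseteq Z_p\subseteq CpB_2^n$. Since $\gamma(B)\geq1/2$, we also have $cB_2^n\subseteq B$ and $\int\|x\|_B\,d\gamma\leq C$. In particular $N$ is $C$-Lipschitz. We claim that there is a normalized $\psi$ with
\begin{equation}\label{claim}
J(\psi)\preceq CI\qquad\text{and}\qquad\int N\psi^2\,d\gamma\leq C_0.
\end{equation}

Let $m_0$ be the least power of $2$ with $5C_P/m_0\leq1/16$. If $n<m_0$, take $\psi=1$. Otherwise let $m$ run over the powers of $2$ in $[m_0,n]$. This gives $\ell\leq2\log_2n+2$ norms $N_m^\pm$. Each $p\in[1,n]$ is comparable to one of the numbers $n/m$, so \eqref{Borell} yields
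$$
N\leq\|\cdot\|_B+C\max_{m,\pm}N_m^\pm.
$$
Apply Lemma \ref{merge} to the functions $\ell^{-1}(N_m^\pm/C)^q$, with the $\psi$'s from Lemma \ref{series}, and to $\|\cdot\|_B$, with $\psi=1$. Here $\alpha\leq C\sum_mm^{-1/2}\leq C$ and $\beta\leq C$. Since $\ell^{1/q}\leq C$, we obtain \eqref{claim}.

Let $\rho=\psi^2\gamma$. Integration by parts gives
$$
\int(\partial_e\sqrt\rho)^2dx=\int(\partial_e\psi)^2d\gamma+\frac12-\frac14\int\skp{x,e}^2\rho\,dx\leq C.
$$
The cutoff $\chi=\min\{1,(2-N/(2C_0))_+\}$ is $C$-Lipschitz and equals $1$ on a set of $\rho$-measure at least $1/2$. Thus the density proportional to $\chi^2\rho$ is supported in $\{N\leq4C_0\}$ and has Fisher information at most $C$ in every direction. Average it with its reflection in the origin and dilate by an absolute constant.
\end{proof}

\section{Subgaussian and supergaussian estimates}\label{SEC signs}

We pass from densities to signs through the total variation criterion that underlies the Koml\'os bound \cite{GFL}. The following lemma is not new, and we include it only for completeness. To the best of our knowledge, this inductive proof is due to Karingula and Lovett. We write $P_w$ for the translate of a measure $P$ by $w$, and $d_{TV}(P,Q)=\sup_A|P(A)-Q(A)|$.

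\begin{lem}\label{split}
Let $P$ be a compactly supported probability measure on $\R^d$ with barycenter $z$. If $d_{TV}(P,P_{6w_i})\leq1/3$ for $i=1,\dots,k$, then there are signs with $z+\sum_i\eps_iw_i\in\conv(\supp P)$.
\end{lem}

\begin{proof}
We use induction on $k$, for all $d$ at once. The case $k=0$ is trivial. Put $w=w_k$ and define a probability measure on $\R^{d+1}$ by
$$
P'=\tfrac12(P_{3w}\vee P_{-3w})\otimes\delta_0+\tfrac12(P_{3w}\wedge P_{-3w})\otimes\delta_1.
$$
Its barycenter is $(z,\beta)$ with $\beta=\frac12(1-d_{TV}(P,P_{6w}))\geq1/3$. Since
$$
|a\vee b-a'\vee b'|+|a\wedge b-a'\wedge b'|\leq|a-a'|+|b-b'|,
$$
the measure $P'$ satisfies the hypothesis for the vectors $(w_i,0)$, $i<k$. So for suitable signs and $y=z+\sum_{i<k}\eps_iw_i$, the point $(y,\beta)$ is a convex combination of points of $\supp P'$.

If $(x,0)\in\supp P'$, one of the points $x\pm3w$ lies in $\supp P$. If $(x,1)\in\supp P'$, both do. Hence there is $a$ with $|a|\leq1-\beta\leq2/3$ such that $y+3(a+t)w\in\conv(\supp P)$ for all $|t|\leq\beta$. Choose $t$ with $a+t=\pm1/3$.
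\end{proof}

\begin{cor}\label{balance}
Let $X$ and $B$ be as in Theorem \ref{density}. For any $v_1,\dots,v_k\in B_2^n$ there are signs with $\sum_i\eps_iv_i\in C(\mathcal G(X)\cap B)$.
\end{cor}

\begin{proof}
By the Cauchy--Schwarz inequality, the density $f$ of Theorem \ref{density} satisfies $\int|f(x+v)-f(x)|\,dx\leq\int|\partial_vf|\,dx\leq|v|$. Apply Lemma \ref{split} to $f\,dx$, with $z=0$ and $w_i=v_i/9$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{diagonal}]
Let $X$ be uniform on $K/L_K$. By Corollary \ref{balance} with $B=\R^n$, there is a diagonal direction $\theta$ with $\sqrt n\,\theta\in C\mathcal G(X)$. For $1\leq p\leq n$ this means that $h_{Z_p}(\theta)\leq C\sqrt p$ and $\|\theta\|_{Z_p}\leq C/\sqrt p$. Since $1=|\theta|^2\leq h_{Z_p}(\theta)\|\theta\|_{Z_p}$, we get
\begin{equation}\label{moments}
c\sqrt p\leq\|\skp{X,\theta}\|_p\leq C\sqrt p,\qquad1\leq p\leq n.
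\end{equation}
The upper bound extends to all $p$, because $\|\skp{X,\theta}\|_\infty\leq C\|\skp{X,\theta}\|_n$. Markov's inequality then gives the subgaussian estimate. For the supergaussian one, apply the first inequality in \eqref{tails} with $p=Ct^2\leq n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Bernstein}]
We may assume $b=1$, so that $\sigma\geq1$. Write $\xi_i=\skp{X,v_i}$, where $X$ is isotropic and log-concave and $|v_i|^2=\Var\xi_i$.

Give each set of indices the weight $\sum|v_i|^2$. Starting from singletons, merge two groups as long as both have weight at most $1/2$. We end with $k\leq2\sigma^2+1$ groups, each of weight at most $1$. By the parallelogram law, the vectors of the $j$-th group have a signed sum $u_j$ with $|u_j|\leq1$.

Let $d\leq k\leq3\sigma^2$ be the dimension of the span of the $u_j$. There is nothing to prove if $d=0$. Otherwise apply Corollary \ref{balance} to the projection of $X$ onto this span. We obtain $u=\sum_j\pm u_j$ with $\|\skp{X,u}\|_p\leq C\sqrt{dp}$ for $p\leq d$. For $p\geq d$, \eqref{Borell} gives $\|\skp{X,u}\|_p\leq Cp$. This proves the moment bound, and the tail bound follows from Markov's inequality.
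\end{proof}

As a consequence, there are exponentially many well separated diagonal directions in which random polytopes have Gaussian width, for the whole range of $N$. Let $K_N=\conv\{\pm x_1,\dots,\pm x_N\}$, where the $x_i$ are independent and uniform in $K$.

\begin{cor}
For every isotropic convex body $K\subseteq\R^n$ and every orthonormal basis there is a set $T$ of at least $\frac14e^{cn}$ diagonal directions, with $|\skp{\theta,\theta'}|\leq1/2$ for distinct $\theta,\theta'\in T$, such that each $\theta\in T$ satisfies the conclusion of Theorem \ref{diagonal} and
$$
\E h_{K_N}(\theta)\sim\sqrt{\log N}\,L_K\qquad\text{for all }2\leq N\leq e^n.
$$
\end{cor}

\begin{proof}
Let $X$ be uniform on $K/L_K$. Take a maximal separated family $T$ of diagonal directions with $\sqrt n\,\theta\in C\mathcal G(X)$, where $C$ is the constant of Corollary \ref{balance}. The set
$$
B=\Big\{x:\ |\skp{x,\theta'}|\leq\sqrt{2\log(4\#T)}\ \text{ for all }\theta'\in T\Big\}
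$$
has Gaussian measure at least $1/2$. Corollary \ref{balance} gives a direction $\theta$ of the same kind with $|\skp{\theta,\theta'}|\leq C\sqrt{2\log(4\#T)/n}$ for all $\theta'\in T$. By maximality this bound exceeds $1/2$, so $4\#T\geq e^{cn}$.

For $\theta\in T$, the variable $h_{K_N}(\theta)/L_K$ is the maximum of $N$ independent copies of $|\skp{X,\theta}|$. Its mean is estimated from both sides by \eqref{tails} and \eqref{moments} with $p\sim\log N$.
\end{proof}

\section{Estimates with the Gaussian constant}\label{SEC sharp}

In this section we prove Theorem \ref{Cramer}. An extremal argument, in the spirit of Beck and Fiala \cite{BF}, fixes most of the signs while keeping the Laplace transform almost Gaussian. Theorem \ref{Bernstein} then handles the remaining ones.

Let $X$ be isotropic and log-concave with law $\mu$, and let $\Lambda(y)=\log\E e^{\skp{X,y}}$. The set $\{\Lambda<\infty\}$ is open, and $\Lambda$ is smooth on it. The Hessian $A(y)=\nabla^2\Lambda(y)$ is the covariance of the log-concave measure $d\mu_y=e^{\skp{x,y}-\Lambda(y)}d\mu$. The function $\Lambda$ is nonnegative and nondecreasing along rays from the origin. By \eqref{Borell}, for $0<\eps\leq1$,
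\begin{equation}\label{small}
\big|\Lambda(y)-|y|^2/2\big|\leq\eps|y|^2\qquad\text{if }|y|\leq c_1\eps.
\end{equation}

\begin{lem}\label{eigen}
Let $0<\eps\leq1/2$.
\begin{enumerate}
\item If $\Lambda(2y)<\infty$, at most $C\Lambda(2y)/\eps^2$ eigenvalues of $A(y)$ lie outside $[1-\eps,1+\eps]$.
\item If $\Lambda(y)<\infty$, at most $\Lambda(y)+3$ eigenvalues of $A(y)$ exceed an absolute constant $C_1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For an isotropic log-concave $Z$ and a symmetric matrix $M$, Theorem \ref{known}(1) gives $\Var\skp{MZ,Z}\leq4C_P\|M\|_{HS}^2$. Hence $\|\E\skp{Z,v}Z\otimes Z\|_{HS}\leq C|v|$. Put $A_t=A(ty)$ and $g(t)=\Lambda(ty)$. Applying this bound to the isotropic image of $\mu_{ty}$, we get
$$
\big\|A_t^{-1/2}A_t'A_t^{-1/2}\big\|_{HS}\leq C\sqrt{g''(t)}.
$$
Since $\frac{d}{dt}\tr(\log A_t)^2=2\tr\big((\log A_t)A_t^{-1/2}A_t'A_t^{-1/2}\big)$ and $A_0=I$, it follows that
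$$
\|\log A_1\|_{HS}\leq C\int_0^1\sqrt{g''(t)}\,dt\leq C\sqrt{g'(1)}\leq C\sqrt{\Lambda(2y)}.
$$
Each eigenvalue outside $[1-\eps,1+\eps]$ contributes at least $\eps^2/4$ to $\|\log A_1\|_{HS}^2$.

(2) Let $P$ be the projection onto the span of the eigenvectors in question, of rank $k\geq1$, and let $D=\{x:|Px|\leq2\sqrt k\}$. Then $\mu(D)\geq3/4$, and so
$$
\mu_y(D)\geq e^{-\Lambda(y)}\mu\big(D\cap\{\skp{x,y}\geq0\}\big)\geq e^{-\Lambda(y)}\Big(\frac1e-\frac14\Big)\geq e^{-\Lambda(y)-3}.
$$
By Theorem \ref{known}(2), the image of $\mu_y$ under $P$ has density at most $C^kC_1^{-k/2}$. Thus $\mu_y(D)\leq e^{-k}$ if $C_1$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Cramer}]
It is enough to prove the statement for $\eps\leq1/2$ with $1\pm C\eps$ in place of $1\pm\eps$. We may assume that $b=1$ and that every $a_i=\sqrt{\Var\xi_i}$ is positive. Then $X=(\xi_i/a_i)_i$ is isotropic. Signed sums correspond to the vertices of the box $Q=\prod_i[-a_i,a_i]$, all of which have length $\sigma$.

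Put $s_0=c_2\eps^{5/2}$ with $c_2$ small. If $s_0\sigma\leq c_1\eps$, every vertex works by \eqref{small}. Otherwise let $r$ be the least integer with $s_0(1+\eps)^{-r}\sigma\leq c_1\eps$, and set
$$
\mathcal S=\{\pm s_0(1+\eps)^{-j}:0\leq j\leq r\}.
$$
Every $s\in\mathcal S$ satisfies $|s|\sigma\geq c_1\eps/2$. Consider the points $x\in Q$ such that
\begin{align}
\Lambda(sx)&\leq C_1s^2|x|^2&&\text{for }s=\pm2s_0,\label{top}\\
\big|\Lambda(sx)-s^2|x|^2/2\big|&\leq\eps s^2|x|^2&&\text{for }s\in\mathcal S.\label{grid}
\end{align}
They form a compact set containing $0$. Indeed, \eqref{top} defines a closed set by lower semicontinuity, and on that set the functions in \eqref{grid} are continuous. Choose such an $x$ with $|x|$ maximal. Call $i$ \emph{free} if $|x_i|<a_i$, and let $k$ be the number of free indices. We claim that $k\leq\eps^2\sigma^2$.

Suppose that a unit vector $h$, supported on the free indices, is orthogonal to
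\begin{itemize}
\item $x$, and $\nabla\Lambda(sx)$ for $s\in\mathcal S\cup\{\pm2s_0\}$;
\item the eigenvectors of $A(\pm2s_0x)$ with eigenvalue larger than $C_1$;
\item the eigenvectors of $A(sx)$, $s\in\mathcal S$, with eigenvalue outside $[1-\eps,1+\eps]$.
\end{itemize}
Then $|x+th|^2=|x|^2+t^2$, and as $t\to0$,
$$
\Lambda(s(x+th))=\Lambda(sx)+\tfrac12s^2t^2\skp{A(sx)h,h}+o(t^2).
$$
In each of \eqref{top} and \eqref{grid} the left side increases by at most half as much as the right side, up to $o(t^2)$. So $x+th$ satisfies all the constraints for small $t$, contrary to maximality.

Hence $k$ is at most the number of linear conditions above. For $s\in\mathcal S$ we have $\Lambda(2sx)\leq Cs^2\sigma^2$, by \eqref{top}, \eqref{grid} and monotonicity along rays. Moreover $1\leq Cs^2\sigma^2/\eps^2$. Lemma \ref{eigen} therefore gives
$$
k\leq C\frac{\sigma^2}{\eps^2}\sum_{s\in\mathcal S}s^2\leq C\frac{\sigma^2s_0^2}{\eps^3}\leq\eps^2\sigma^2,
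$$
as claimed. In particular $(1-\eps^2)\sigma^2\leq|x|^2\leq\sigma^2$. Using monotonicity between consecutive points of $\mathcal S$, and \eqref{small} near the origin, we obtain
\begin{equation}\label{fractional}
\big|\Lambda(sx)-s^2\sigma^2/2\big|\leq C\eps s^2\sigma^2,\qquad|s|\leq s_0.
\end{equation}

If $k=0$ we are done. Otherwise we round $x$ to a vertex by the binary method of \cite{LSV}. Consider the norm
$$
\|w\|_*=\sup_{p\geq1}\frac{\|\skp{X,w}\|_p}{\sqrt{kp}+p}.
$$
By Theorem \ref{Bernstein}, every set $F$ of free indices has signs with $\|\sum_{i\in F}\pm a_ie_i\|_*\leq C$. Write $x_i=a_i(2y_i-1)$ with $y_i\in[0,1]$. Suppose first that all $y_i$ are multiples of $2^{-j}$, and let $F$ index the odd multiples. Adding $\pm2^{-j}$ to these, with the signs just found, makes all $y_i$ multiples of $2^{1-j}$ and moves $x$ by at most $C2^{1-j}$ in $\|\cdot\|_*$. Iterating, we reach a vertex within distance $2C$.

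For general $x$ we approximate the free $y_i$ by dyadic numbers. As there are finitely many vertices, some vertex $z$ satisfies $\|z-x\|_*\leq2C$. Put $w=z-x$. Since $\skp{X,w}$ is centered, expanding the exponential gives
$$
\Lambda(sw)\leq Cks^2\leq C\eps^2\sigma^2s^2,\qquad|s|\leq c.
$$

Finally, convexity of $\Lambda$ gives
\begin{align*}
\Lambda(sz)&\leq(1-\eps)\Lambda\Big(\frac{sx}{1-\eps}\Big)+\eps\Lambda\Big(\frac{sw}{\eps}\Big),\\
\Lambda((1-\eps)sx)&\leq(1-\eps)\Lambda(sz)+\eps\Lambda\Big(-\frac{(1-\eps)sw}{\eps}\Big).
\end{align*}
For $|s|\leq s_0/2$ the terms containing $w$ are at most $C\eps s^2\sigma^2$. Together with \eqref{fractional}, this yields $|\Lambda(sz)-s^2\sigma^2/2|\leq C\eps s^2\sigma^2$.
\end{proof}

\begin{cor}\label{moderate}
For each $n$ let $K^{(n)}\subseteq\R^n$ be an isotropic convex body, with any orthonormal basis, and let $1\leq T_n=o(\sqrt n)$. There are diagonal directions $\theta_n$ such that, for $x$ uniform in $K^{(n)}$, the variables $\zeta_n=\skp{x,\theta_n}/L_{K^{(n)}}$ converge in law to a standard Gaussian, and
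$$
\log\Pro(\zeta_n\geq t_n)=-(1+o(1))\frac{t_n^2}{2}
$$
whenever $t_n\to\infty$ and $t_n\leq T_n$.
\end{cor}

\begin{proof}
Apply Theorem \ref{Cramer} with $\eps$ tending to $0$ so slowly that $\eps^{5/2}\sqrt n/T_n\to\infty$. For every $\lambda\in\R$ and every sequence $1\leq t_n\leq T_n$ we get $t_n^{-2}\log\E e^{\lambda t_n\zeta_n}\to\lambda^2/2$. For $t_n=1$ this gives convergence in law. For $t_n\to\infty$ it gives the tail estimate, by the G\"artner--Ellis theorem.
\end{proof}

\end{document}
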